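\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{conj}{The Barratt Conjecture}
\newtheorem*{conjs}{The Strong Barratt Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\HZ}{H\mathbb{Z}_{(p)}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\C}{\mathcal{C}_k(n)}
\newcommand{\wB}{\widetilde{B}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\crn}{\operatorname{cr}_n}
\DeclareMathOperator*{\colim}{colim}

\title[The Barratt Conjecture is false]{Applications of Morava $E$--theory to the exponent problem:\\ the Barratt Conjecture is false}
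\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Modules over Morava $E$--theory are used to detect equivariant maps of finite free $\Sigma_n$--spectra on the homotopy groups of extended powers of finite complexes. Applied to James--Hopf maps, this shows that the logarithmic rate of exponent growth found by Barratt and by Grbi\'c and Wu is optimal, however many times one loops. Hence the Barratt Conjecture and its strong version fail at every prime. For $p^r\neq 2$ and every $t$ there is a finite double suspension whose identity map has order $p^r$ and whose homotopy groups contain elements of order $p^{r+t}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

One of the oldest problems of unstable homotopy theory is to bound the orders of elements in the homotopy groups of a space. If $p^r$ annihilates a map of spectra, then it annihilates the image of that map on homotopy groups. For a map out of a suspension this fails, because composition is not bilinear. In this paper we determine exactly how badly it can fail.

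Let $p$ be a prime. We write $X^{(n)}$ for the $n$--fold smash power of a space or spectrum $X$, and $P^n(q)=S^{n-1}\cup_q e^n$ for a Moore space. For a connected complex $X$, let $J(X)\simeq\Omega\Sigma X$ be the James construction and $\{J_n(X)\}$ its filtration by word length. A map $f\colon X\to\Omega Y$ has a multiplicative extension $J(f)\colon J(X)\to\Omega Y$. The following upper bound is due to Grbi\'c and Wu \cite[Theorem 1.3(1)]{GW}. The corresponding rate of growth for homotopy groups goes back to Barratt \cite{Barratt}.

\begin{thm}[Grbi\'c--Wu]\label{upper}
Let $X$ be a suspension and let $f\colon X\to\Omega Y$ satisfy $p^r[f]=0$. If $n<p^{t+1}$, then $p^{r+t}$ annihilates the class of $J(f)|_{J_n(X)}$ in $[J_n(X),\Omega Y]$.
\end{thm}

It has long been expected that this growth is not seen by homotopy groups, and that it disappears after one more looping.

\begin{conj}
If $g\colon\Sigma^2X\to Y$ has order $p^r$, then $p^{r+1}$ annihilates the image of $g_*\colon\pi_*(\Sigma^2X)\to\pi_*(Y)$. In particular $p^{r+1}\pi_*(\Sigma^2X)=0$ whenever the identity of $\Sigma^2X$ has order $p^r$.
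\end{conj}

\begin{conjs}
If $g\colon\Sigma^2X\to Y$ has order $p^r$, then $p^{r+1}[\Omega^2g]=0$ in $[\Omega^2\Sigma^2X,\Omega^2Y]$.
\end{conjs}

Our main result says that the bound in Theorem~\ref{upper} is attained for all $p$, $r$ and $t$. It is attained by a homotopy class, and at the first possible stage $n=p^t$ of the James filtration.

\begin{thm}\label{main}
Let $p$ be a prime, let $r,t,\ell\geq1$ and let $\varepsilon>0$. There are an integer $c$, finite complexes $X$ and $Y$ with $X$ a $(c-1)$--connected $\ell$--fold suspension, and a map $f\colon X\to\Omega Y$ of order $p^r$, such that the following hold.
\begin{enumerate}
\item There is a class $\alpha\in\pi_N(J_{p^t}(X))$, with $\ell<N<(p^t+\varepsilon)c$, such that $J(f)_*\alpha$ has order exactly $p^{r+t}$.
\item For $p^t\leq n<p^{t+1}$ and $0\leq i\leq\ell$, the map $\Omega^i\bigl(J(f)|_{J_n(X)}\bigr)$ has order exactly $p^{r+t}$.
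\item If $p^r\neq2$, one can take $Y=\Sigma X$ and $f$ the canonical inclusion.
\end{enumerate}
\end{thm}

Taking $t\geq2$ disproves both conjectures, for every $p$ and every $r$. The next theorem shows that the special case of the identity map cannot be repaired by enlarging $p^{r+1}$ or by discarding finitely many homotopy groups.

\begin{thm}\label{noexp}
Suppose that $p^r\neq2$.
\begin{enumerate}
\item For every $t\geq1$ there is a finite double suspension $Z$ whose identity map has order $p^r$, such that infinitely many of the groups $\pi_j(Z)$ contain an element of order $p^{r+t}$.
\item There is a double suspension of finite type whose identity map has order $p^r$ and which has no homotopy exponent at $p$.
\end{enumerate}
\end{thm}

The hypothesis $p^r\neq2$ is forced, since no finite suspension has identity map of order $2$ (see Section~\ref{sec4}).

The positive evidence for the conjectures comes from Moore spaces. For odd $p$, Cohen, Moore and Neisendorfer \cite{CMN} found elements of order $p^{r+1}$ in $\pi_*(P^n(p^r))$, and Neisendorfer \cite{N} proved that $p^{r+1}$ is an exponent. Theriault \cite{Th} treated $P^n(2^r)$ for $r\geq6$. Cohen's combinatorial groups were designed to attack the strong conjecture, and that programme was developed in \cite{GW,CMW,HW}. Both conjectures are still listed as such in the recent book \cite[Conjecture 7.4.7]{Y}. The elements of \cite{CMN} correspond to $t=1$, and we know of no earlier example with $t\geq2$.

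The proof has two parts. The first is algebraic. The $n$-th Goodwillie derivative of the functor $X\mapsto\Omega^k\Sigma^kX$ has as its homology a Lie module for the symmetric group $\Sigma_n$. We show that passing from $X$ to the cofibre of $p^r$ induces on this module a map of order exactly $p^{r+t}$ when $n=p^t$ (Proposition~\ref{algebra}). This is a statement about a functor. The second part realises it by one homotopy class of one complex, by means of the following general theorem.

\begin{thm}\label{realintro}
Let $\theta\colon Q\to W$ be a map of finite free $\Sigma_n$--spectra such that the equivariant composite $Q\to W\to\HZ\wedge W$ is essential. Then there is a finite spectrum $A$ for which
\[
\theta_*\colon\pi_*\bigl((Q\wedge A^{(n)})_{h\Sigma_n}\bigr)\lra\pi_*\bigl((W\wedge A^{(n)})_{h\Sigma_n}\bigr)
\]
is non-zero.
\end{thm}

To prove it we encode a covering space of a finite complex as a module over a Morava $E$--theory of large height, and then descend to the sphere spectrum. Several known ideas enter. The encoding is modelled on Hochster's formula for the local cohomology of Stanley--Reisner rings \cite[Chapter II]{Stanley} and uses tensor idempotents in the sense of Balmer and Favi \cite{BF}. The descent rests on the Galois property of Morava $E$--theory, due to Morava, Devinatz and Hopkins \cite{DH} and formulated in those terms by Rognes \cite{Rognes}. The trace computation in Proposition~\ref{algebra} is a variant of the classical one which shows that a Lie idempotent of degree $n$ has $n$ in its denominators; see \cite[Chapter 8]{R}. The Goodwillie tower was used to obtain upper bounds for torsion by Burklund and Senger \cite[Appendix A]{BS}.

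Our complexes come from compactness arguments and are not explicit. They also depend on $t$. We therefore do not decide whether each \emph{finite} suspension of finite order has some homotopy exponent, which is a special case of Moore's conjecture \cite{Selick}.

Section~\ref{sec2} proves Theorem~\ref{realintro}. Section~\ref{sec3} contains the computation with Lie modules and uses it to construct homotopy classes whose James--Hopf invariants have large order. Theorems~\ref{main} and~\ref{noexp} are deduced in Section~\ref{sec4}.

\section{Geometrical realisations}\label{sec2}

Throughout, $G=\Sigma_n$. We work with $\infty$--categories \cite{HA}, so all limits and colimits are homotopy limits and colimits. A \emph{$G$--spectrum} is a functor from $BG$ to spectra, and $[Q,W]^G$ denotes homotopy classes of maps of $G$--spectra. We omit $\Sigma^\infty$ when no confusion can arise, and we let $EG^{[b]}$ be the $b$--skeleton of a model for $EG$ of finite type.

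\subsubsection*{Finite free spectra}

A $G$--spectrum is \emph{finite free} if it is built from finitely many cells $\Sigma^iG_+$. Such spectra are compact. They are closed under Spanier--Whitehead duality $D$, and under smashing with any $G$--spectrum whose underlying spectrum is finite. For $Q$ finite free, the norm map gives an isomorphism
\begin{equation}\label{duality}
[Q,N]^G\cong\pi_0\bigl((DQ\wedge N)_{hG}\bigr),
\end{equation}
natural in the $G$--spectrum $N$.

\begin{lem}\label{cover}
Every finite free $G$--spectrum $P$ is a retract of $\Sigma^{-j}\wB_+$ for some $j$ and some principal $G$--covering $\wB\to B$ of a finite simplicial complex.
\end{lem}

\begin{proof}
The attaching map of a free cell is a non-equivariant stable map from a sphere, so it desuspends after enough suspensions. By induction on the cells, $\Sigma^jP\simeq\Sigma^\infty P'$ for a finite pointed $G$--complex $P'$. By compactness, $\Sigma^\infty P'\simeq P'\wedge EG_+$ is a retract of $P'\wedge EG^{[b]}_+$ for large $b$. The latter is a stable retract of $(P'\times EG^{[b]})_+$, since the basepoint of $P'$ is fixed. Take for $B$ a finite simplicial complex homotopy equivalent to $(P'\times EG^{[b]})/G$, and pull back the covering.
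\end{proof}

\subsubsection*{Morava $E$--theory and local cohomology}

Let $E$ be the Morava $E$--theory of the Honda formal group of height $h$ over $\mathbb{F}_{p^h}$. It is an $E_\infty$--ring \cite{GH} with
\[
E_*=\mathbb{W}[[u_1,\ldots,u_{h-1}]][u^{\pm1}],
\]
where $\mathbb{W}$ is the ring of Witt vectors of $\mathbb{F}_{p^h}$. In this section $\otimes$, applied to $E$--modules, means the smash product over $E$. Put $\m=(p,u_1,\ldots,u_{h-1})$, and let $E/\m$ be the corresponding Koszul module. We use the following standard facts.
\begin{itemize}
\item[(E1)] For any spectrum $T$ we have $E_*T=E_*\otimes_{BP_*}BP_*T$, where $v_i\mapsto u_iu^{1-p^i}$ for $1\leq i<h$. If $T$ is finite, then $BP_*T$ is a finitely presented $BP_*$--module, because $BP_*$ is coherent; compare \cite{CS}.
\item[(E2)] The spectrum $E/\m$ is a wedge of suspensions of $K(h)$. An $E$--module $N$ is $K(h)$--acyclic if and only if $E/\m\otimes N=0$; see \cite{HS}.
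\item[(E3)] The ring $\pi_*L_{K(h)}(E^{(n)})$ is the ring of continuous functions $\mathbb{G}^{n-1}\to E_*$, where $\mathbb{G}$ is the extended Morava stabiliser group, a profinite group. One of the $n$ unit maps from $E$ is the inclusion of the constant functions, and the multiplication map to $E$ is evaluation at the identity \cite[Section 2]{DH}.
\end{itemize}

For $a\in E_0$ let $\Gamma_a$ be the fibre of $E\to E[a^{-1}]$. The element $1/a$ defines a map of $E$--modules
\[
\xi_a\colon\Sigma^{-1}E\lra\Sigma^{-1}E[a^{-1}]\lra\Gamma_a,
\]
whose composite with $\Gamma_a\to E$ is null. Given $a_1,\ldots,a_m\in E_0$, put
\[
\Gamma=\Gamma_{a_1}\otimes\cdots\otimes\Gamma_{a_m},
\]
and let $\xi\colon S^{-m}\to\Gamma$ be the restriction of $\xi_{a_1}\otimes\cdots\otimes\xi_{a_m}$ along the unit of $E$.

\begin{lem}\label{detect}
Let $T$ be a finite spectrum, and let $y\in\pi_*T$ have non-zero Hurewicz image in $H_*(T;\Zp)$. For every $m\geq1$ there are a height $h$ and elements $a_1,\ldots,a_m\in E_0$ such that $(\xi\wedge1)_*y\neq0$ in $\pi_*(\Gamma\wedge T)$.
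\end{lem}

\begin{proof}
By (E1) there are an integer $b$ and a module $N_0$ over $R_0=\Zp[v_1,\ldots,v_b]$ such that $BP_*T=BP_*\otimes_{R_0}N_0$. Enlarging $b$, we may assume that $y$ maps to $1\otimes y_0$ with $y_0\in N_0$. The Thom map $BP_*T\to H_*(T;\Zp)$ kills all multiples of the $v_i$. Hence the image $\bar y_0$ of $y_0$ in $\bar N_0=N_0/(v_1,\ldots,v_b)$ is non-zero.

Take $h=b+m+1$ and $a_i=u_{b+i}$. Then $E_*T=E_*\otimes_{R_0}N_0$. Put $I_0=E_*$ and define $I_i$ by the exact sequences
\[
0\lra I_{i-1}\lra I_{i-1}[a_i^{-1}]\lra I_i\lra0.
\]
As an $R_0$--module, $I_i$ is a direct sum of copies of $\mathbb{W}[[u_1,\ldots,u_b,a_{i+1},\ldots,a_m]][u^{\pm1}]$, so it is flat. The sequences therefore stay exact after tensoring with $N_0$. By induction on $i$ we obtain
\[
\pi_*(\Sigma^m\Gamma\wedge T)=I_m\otimes_{R_0}N_0,\qquad(\xi\wedge1)_*y=\pm\frac{1}{a_1\cdots a_m}\otimes y_0.
\]
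Taking the coefficient of $1/(a_1\cdots a_m)$ and setting $u_1=\cdots=u_b=0$ gives an $R_0$--linear map $I_m\to\mathbb{W}[u^{\pm1}]$, where the $v_i$ act as zero on the target. It sends our class to $\pm1\otimes\bar y_0\in\mathbb{W}[u^{\pm1}]\otimes_{\Zp}\bar N_0$. This is non-zero because $\mathbb{W}$ is faithfully flat over $\Zp$.
\end{proof}

\subsubsection*{Covering spaces as tensor powers}

The next proposition is the main construction. The group $G$ acts on $A^{\otimes n}$ by permuting the factors, and trivially on $\Gamma$.

\begin{proposition}\label{encode}
Let $\wB\to B$ be a principal $G$--covering of a simplicial complex with vertex set $V=\{1,\ldots,m\}$, and let $a_1,\ldots,a_m\in E_0$. There are an $E$--module $A$ and maps of $G$--spectra
\[
S^{1-m}\wedge\wB_+\lra A^{\otimes n}\lra\Sigma\Gamma\wedge\wB_+
\]
whose composite is $\Sigma\xi\wedge1$.
\end{proposition}

\begin{proof}
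Let $\mathcal{P}$ be the poset of all subsets of $V$. The tensor product of the arrows $\Gamma_{a_v}\to E$ is a cube
\[
\mathcal{P}\lra\mathrm{Mod}_E,\qquad\sigma\longmapsto\Gamma(\sigma)=\bigotimes_{v\notin\sigma}\Gamma_{a_v},
\]
with $\Gamma(\emptyset)=\Gamma$ and $\Gamma(V)=E$. Each $\Gamma(\sigma)\to E$ is idempotent, that is, it becomes an equivalence after tensoring with $\Gamma(\sigma)$. Idempotent objects over $E$ form a poset in which the meet is the tensor product; see \cite{BF}, or \cite[Section 4.8.2]{HA} applied to the opposite category. Since $\Gamma(\sigma)\otimes\Gamma(\tau)\simeq\Gamma(\sigma\cap\tau)$, the cube is a symmetric monoidal functor on $(\mathcal{P},\cap)$.

By \cite[Section 4.8.1]{HA} it extends to a colimit-preserving symmetric monoidal functor $\Phi$ from presheaves of spaces on $\mathcal{P}$ to $E$--modules. The monoidal structure on presheaves is the Cartesian product, because $\cap$ is the product in $\mathcal{P}$.

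Let $U$ be the cofibre of $\Gamma\to E$. It is an idempotent commutative $E$--algebra, and
\[
e(\sigma):=U\otimes\Gamma(\sigma)\simeq\operatorname{cofib}\bigl(\Gamma(\emptyset)\to\Gamma(\sigma)\bigr),
\]
naturally in $\sigma$. In particular $e(\emptyset)=0$.

A finite covering $\pi\colon C\to B$ defines a presheaf of sets $h_C$ on $\mathcal{P}$. For $\sigma\neq\emptyset$, the set $h_C(\sigma)$ consists of the simplices of $C$ lying over $\sigma$, and $h_C(\emptyset)$ is a point. Put $\Psi(C)=U\otimes\Phi(h_C)$. The category of elements of $h_C$ is the poset of simplices of $C$ with an initial object adjoined. The functor $e$ vanishes on that object, so it is left Kan extended from the others, and
\begin{equation}\label{psi}
\Psi(C)\simeq\colim_{s}e(\pi s),
\end{equation}
where $s$ runs over the non-empty simplices of $C$. Thus $\Psi$ takes disjoint unions to direct sums. Moreover $(h_C)^n$ is the presheaf of the $n$--fold fibre product $C\times_B\cdots\times_BC$. Since $\Phi$ is symmetric monoidal and $U^{\otimes n}\simeq U$, there is a $G$--equivariant equivalence
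\[
\Psi(C)^{\otimes n}\simeq\Psi(C\times_B\cdots\times_BC).
\]

Now take $C=\wB\times_G\{1,\ldots,n\}$ and $A=\Psi(C)$. The $n$--tuples of distinct points form a union of components of $C\times_B\cdots\times_BC$, which is $G$--isomorphic to $\wB$. Therefore $\Psi(\wB)$ is an equivariant summand of $A^{\otimes n}$. It suffices to factor $\Sigma\xi\wedge1$ through $\Psi(\wB)$.

Null homotopies of the composites $\Sigma^{-1}E\to\Gamma_{a_v}\to E$ give maps of arrows
\[
(\Sigma^{-1}E\to0)\lra(\Gamma_{a_v}\to E).
\]
Their tensor product is a map of cubes $O(\sigma)\to\Gamma(\sigma)$, where $O(\emptyset)=\Sigma^{-m}E$ and $O(\sigma)=0$ for $\sigma\neq\emptyset$. Take the cofibres of the maps out of the initial vertices, together with their connecting maps. On the poset of non-empty subsets this gives natural transformations
\[
\Sigma^{1-m}E\lra e(\sigma)\lra\Sigma\Gamma
\]
from and to constant functors, whose composite is the constant map $\Sigma(\xi_{a_1}\otimes\cdots\otimes\xi_{a_m})$. Pull them back to the $G$--poset of simplices of $\wB$, whose nerve is the barycentric subdivision of $\wB$, and take colimits. By \eqref{psi}, restriction along the unit of $E$ gives the required factorisation.
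\end{proof}

\subsubsection*{Reduction to small modules}

For a $G$--spectrum $Q$ write
\[
Q[A]=(Q\wedge A^{(n)})_{hG}\quad\text{and}\quad Q\langle A\rangle=(Q\wedge A^{\otimes n})_{hG},
\]
where $A$ is a spectrum in the first case and an $E$--module in the second. Both functors of $A$ preserve filtered colimits. Call an $E$--module \emph{small} if it lies in the thick subcategory generated by $E/\m$.

\begin{lem}\label{small}
Let $\theta\colon Q\to W$ be a map of $G$--spectra with $W$ finite free. If $\theta_*\colon\pi_*Q\langle A\rangle\to\pi_*W\langle A\rangle$ is non-zero for some $E$--module $A$, then it is non-zero for some small $E$--module.
\end{lem}

\begin{proof}
Choose $x$ with $\theta_*x\neq0$. Since $A$ is a filtered colimit of perfect modules and $x$ comes from one of them, we may assume that $A$ is perfect.

Let $E_j=E/(p^j,u_1^j,\ldots,u_{h-1}^j)$ be the usual tower of Koszul modules under $E$. The modules $A\otimes E_j$ are small. Because $E_0$ is complete, $N\simeq\lim_jN\otimes E_j$ for every perfect $N$. Applying this to one factor at a time, and using the cofinality of the diagonal in $\mathbb{N}^n$, we get $A^{\otimes n}\simeq\lim_j(A\otimes E_j)^{\otimes n}$. By induction on the cells of $W$,
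\[
W\langle A\rangle\simeq\lim_jW\langle A\otimes E_j\rangle,
\]
and each homotopy group of each $W\langle A\otimes E_j\rangle$ is finite. Hence $\lim^1$ vanishes, and $\theta_*x$ has non-zero image in $\pi_*W\langle A\otimes E_j\rangle$ for some $j$. That image is $\theta_*$ applied to the image of $x$ in $\pi_*Q\langle A\otimes E_j\rangle$.
\end{proof}

\subsubsection*{Descent to the sphere}

An $E$--module $A$ has an underlying spectrum, and there is a canonical equivariant map $A^{(n)}\to A^{\otimes n}$.

\begin{proposition}\label{descent}
If $A$ is a small $E$--module, then $\pi_*Q[A]\to\pi_*Q\langle A\rangle$ is surjective for every $G$--spectrum $Q$.
\end{proposition}

\begin{proof}
Let $R=E^{(n)}$ and $\hat R=L_{K(h)}R$. These are $E_\infty$--rings with $G$--action, and the multiplication $\mu\colon\hat R\to E$ is equivariant for the trivial action on $E$. The spectrum $A^{(n)}$ is an equivariant $R$--module, and $A^{\otimes n}\simeq A^{(n)}\wedge_RE$.

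Let $S$ be the multiplicative set of $G$--invariant idempotents $z\in\pi_0\hat R$ with $\mu(z)=1$. The multiplication of $R$ factors equivariantly as
\begin{equation}\label{chain}
R\lra\hat R\lra\hat R[S^{-1}]\lra E.
\end{equation}
We claim that the last map is a $K(h)$--equivalence. By (E3), $\pi_*(E/\m\otimes\hat R)$ is the module of locally constant functions $\mathbb{G}^{n-1}\to E_*/\m$. Let $z$ be the characteristic function of an open and closed neighbourhood of the identity. The product of the $G$--translates of $z$ lies in $S$ and is a multiple of $z$. So inverting $S$ inverts every such $z$, and leaves the stalk at the identity, which is $E_*/\m$. The claim follows from (E2).

If an $R$--module $N$ is $K(h)$--acyclic, then $A\wedge N=0$ by (E2), since $A$ is small. The bar construction then gives $A^{(n)}\wedge_RN=0$. Consequently $A^{(n)}\wedge_R-$ turns the first and last maps of \eqref{chain} into equivalences. It follows that $A^{(n)}\to A^{\otimes n}$ is equivalent to the filtered colimit, over $z\in S$, of the maps
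\[
A^{(n)}\wedge_R\hat R\lra A^{(n)}\wedge_R\hat R[z^{-1}].
\]
Each of these has an equivariant section, because $z$ is invariant and so $\hat R\simeq\hat R[z^{-1}]\times\hat R[(1-z)^{-1}]$ equivariantly. The functor $\pi_*((Q\wedge-)_{hG})$ preserves split surjections and filtered colimits, and the assertion follows.
\end{proof}

\subsubsection*{Realisation by finite complexes}

We can now prove Theorem~\ref{realintro}, which we restate in the present notation.

\begin{thm}\label{real}
Let $\theta\colon Q\to W$ be a map of finite free $G$--spectra with non-zero image in $[Q,\HZ\wedge W]^G$. Then $\theta_*\colon\pi_*Q[A]\to\pi_*W[A]$ is non-zero for some finite spectrum $A$.
\end{thm}

\begin{proof}
By \eqref{duality}, the identity of $Q$ is a class in $\pi_0((DQ\wedge Q)_{hG})$. Its image under $\theta$ has non-zero Hurewicz image in $H_0((DQ\wedge W)_{hG};\Zp)$. Apply Lemma~\ref{cover} to $DQ$. We obtain a covering $\wB\to B$ and a class $y\in\pi_*((Q\wedge\wB_+)_{hG})$ such that $\theta_*y$ has non-zero Hurewicz image in the $p$--local homology of the finite spectrum $T=(W\wedge\wB_+)_{hG}$.

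Let $m$ be the number of vertices of $B$. Choose $h$ and $a_1,\ldots,a_m$ by Lemma~\ref{detect}, applied to $\theta_*y$, and let $A_1$ be the module of Proposition~\ref{encode}. The first map of that proposition sends $y$ to a class $x\in\pi_*Q\langle A_1\rangle$. The second map sends $\theta_*x$ to $(\Sigma\xi\wedge1)_*\theta_*y\neq0$ in $\pi_*(\Sigma\Gamma\wedge T)$. Hence $\theta_*x\neq0$.

By Lemma~\ref{small} there are a small module $A_2$ and a class in $\pi_*Q\langle A_2\rangle$ not killed by $\theta_*$. By Proposition~\ref{descent} this class lifts to $\pi_*Q[A_2]$, and by naturality the lift is not killed by $\theta_*$. Finally, the spectrum $A_2$ is a filtered colimit of finite spectra, and the lift comes from one of them.
\end{proof}

We shall need to make $A$ highly connected. This is possible by James periodicity.

\begin{lem}\label{period}
Let $\theta\colon Q\to W$ be a map of finite free $G$--spectra, let $A$ be a finite spectrum and let $e\in\Z$. There is an integer $s_0\geq1$ such that, for every positive multiple $s$ of $s_0$, the homomorphism
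\[
\theta_*\colon\pi_{ns+e}Q[\Sigma^sA]\lra\pi_{ns+e}W[\Sigma^sA]
\]
is isomorphic to $\theta_*\colon\pi_eQ[A]\to\pi_eW[A]$.
\end{lem}

\begin{proof}
Let $\rho$ be the real permutation representation of $G$ on $\mathbb{R}^n$. Then
\[
\Sigma^{-ns}Q[\Sigma^sA]=(Q\wedge A^{(n)}\wedge S^{s(\rho-n)})_{hG},
\]
and likewise for $W$. The spectra inside the brackets are bounded below, uniformly in $s$. So there is a $b$, independent of $s$, such that $\pi_e$ is unchanged when the colimit over $BG$ is replaced by the colimit over the skeleton $EG^{[b]}/G$. On this finite complex the class $\rho-n$ in $KO$--theory has finite order $s_0$, because its Pontryagin character vanishes. If $s_0$ divides $s$, then $S^{s(\rho-n)}$ is trivial over the skeleton, and a trivialisation gives the isomorphism.
\end{proof}

\section{Application: Lie modules and James--Hopf maps}\label{sec3}

Fix $r,t\geq1$, and put $q=p^r$ and $n=p^t$. Let $M=S^0\cup_qe^1$ be the Moore spectrum. In this section $\otimes$ is the tensor product over $\Zp$, and $\mathcal{D}$ is the derived category of $\Zp[G]$. We identify $\mathcal{D}$ with the homotopy category of $\HZ$--modules with $G$--action.

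\subsubsection*{Lie modules and the Koszul complex}

Let $\Lambda^j$ be the $j$-th exterior power of the permutation module $\Zp^n$, with basis $e_1,\ldots,e_n$ in degree one. Let $\kappa\colon\Lambda^j\to\Lambda^{j-1}$ be contraction with the linear form $e_i\mapsto1$. The object $\HZ\wedge M^{(n)}$ of $\mathcal{D}$ is the Koszul complex
\[
K=\bigl(\Zp\xrightarrow{\ q\ }\Zp\bigr)^{\otimes n}=\bigl(\Lambda^n\xrightarrow{q\kappa}\cdots\xrightarrow{q\kappa}\Lambda^1\xrightarrow{q\kappa}\Lambda^0\bigr),
\]
with $\Lambda^j$ in degree $j$. The $n$-th smash power of $S^0\to M$ induces the inclusion of $\Lambda^0=\Zp$.

The only property of the Lie module that we need is the hypothesis of the next proposition.

\begin{proposition}\label{algebra}
Let $L$ be a $\Zp[G]$--module whose restriction to $\Sigma_{n-1}$ is free of rank one. Then the inclusion $\eta\colon L\to L\otimes K$ has order exactly $qn=p^{r+t}$ in $\Hom_{\mathcal{D}}(L,L\otimes K)$.
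\end{proposition}

\begin{proof}
The map $x\mapsto x\otimes(e_1+\cdots+e_n)$ is a null homotopy of $qn\eta$. It remains to show that $c\eta=0$ implies that $qn$ divides $c$ in $\Zp$.

The module $L\otimes\Lambda^1$ is induced from the restriction of $L$ to $\Sigma_{n-1}$, so it is free of rank one over $\Zp[G]$. Multiplication by $j$ on $\Lambda^j$ factors equivariantly as $\Lambda^j\to\Lambda^1\otimes\Lambda^{j-1}\to\Lambda^j$, by the coproduct and product of the exterior algebra. Thus multiplication by $j$ on $L\otimes\Lambda^j$ factors through a finitely generated free module. Such a module is coinduced from the trivial group, and $L$ is free over $\Zp$. Therefore
\begin{equation}\label{ext}
j\cdot\Ext^i_{\Zp[G]}(L,L\otimes\Lambda^j)=0\qquad\text{for all }i,j\geq1.
\end{equation}

Let $(P_\bullet,\delta)$ be a projective resolution of $L$, with augmentation $\epsilon\colon P_0\to L$. If $c\eta=0$, there are $G$--maps $s_j\colon P_{j-1}\to L\otimes\Lambda^j$, for $j\geq1$, with
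\[
q\kappa s_1=c\epsilon,\qquad q\kappa s_{j+1}+s_j\delta=0.
\]
In particular $q$ divides $c$. Put $y_j=q^{j-1}s_j$. Since the $p$--adic valuation of $j!$ is at most $j-1$, the maps $y_j$ satisfy
\begin{equation}\label{system}
\kappa y_1=(c/q)\epsilon,\qquad\kappa y_{j+1}+y_j\delta=0,\qquad\operatorname{Im}(y_j)\subseteq j!\,(L\otimes\Lambda^j).
\end{equation}

We modify this solution of \eqref{system} by descending induction until only $y_1$ is non-zero. Suppose that $j\geq2$ and that $y_i=0$ for $i>j$; this holds for $j=n$. Then $y_j\delta=0$, so $y_j/j!$ is a cocycle representing an element of $\Ext^{j-1}(L,L\otimes\Lambda^j)$. By \eqref{ext}, $y_j/(j-1)!$ is a coboundary. Hence $y_j=w\delta$ for a $G$--map
\[
w\colon P_{j-2}\lra(j-1)!\,(L\otimes\Lambda^j).
\]
Replace $y_j$ by $0$ and $y_{j-1}$ by $y_{j-1}+\kappa w$. The new $y_{j-1}$ is still divisible by $(j-1)!$. It satisfies $(y_{j-1}+\kappa w)\delta=y_{j-1}\delta+\kappa y_j=0$, and its composite with $\kappa$ is unchanged because $\kappa^2=0$. So \eqref{system} still holds.

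At the end $y_1\delta=0$. Thus $y_1=g\epsilon$ for a $G$--map $g\colon L\to L\otimes\Lambda^1$ with $\kappa g=(c/q)\Id_L$. Now $g\kappa$ is an endomorphism of the regular module $L\otimes\Lambda^1\cong\Zp[G]$, so its trace over $\Zp$ is divisible by $n!$. This trace equals the trace of $\kappa g$, which is $(c/q)(n-1)!$. Hence $n$ divides $c/q$.
\end{proof}

\subsubsection*{James--Hopf maps}

Put $k=n+1$ and $d=(k-1)(n-1)$, and let $F(X)=\Omega^k\Sigma^kX$. Let $\C$ be the space of ordered configurations of $n$ points in $\mathbb{R}^k$. It is equivariantly homotopy equivalent to a finite free $G$--complex. We recall three groups of results.
\begin{itemize}
\item[(G1)] Goodwillie \cite{G3} associates to $F$ a tower $\{P_nF\}$. Its $n$-th layer is $D_nF(X)\simeq\Omega^\infty\bigl((\partial_nF)[X]\bigr)$ for a $G$--spectrum $\partial_nF$, naturally in $F$ and $X$. The $n$-th cross-effects satisfy
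\[
\crn P_nF(X_1,\ldots,X_n)\simeq\crn D_nF(X_1,\ldots,X_n)\simeq\Omega^\infty(\partial_nF\wedge X_1\wedge\cdots\wedge X_n).
\]
The spectrum $\partial_n\Id$ is a wedge of $(n-1)!$ spheres of dimension $1-n$ \cite{J}. If $Y$ is $b$--connected with $b\geq1$, then $Y\to P_n\Id(Y)$ is $((n+1)b+1)$--connected \cite{G2,G3,J}. Since $P_nF=\Omega^k\circ P_n\Id\circ\Sigma^k$, the spectrum $\partial_nF$ is a wedge of $(n-1)!$ spheres of dimension $d$, and $F(X)\to P_nF(X)$ is at least $(n+1)s$--connected when $X$ is $s$--connected.
\item[(G2)] For connected $X$ there is a natural James--Hopf map
\[
j_n\colon F(X)\lra\Omega^\infty\Sigma^\infty\bigl(\C_+\wedge_GX^{(n)}\bigr).
\]
On the $n$-th filtration of the configuration space model of $F(X)$ it is the projection to the $n$-th filtration quotient \cite{Snaith,CMT}. This model is defined for all $X$ and has the same Goodwillie tower as $F$, so we do not distinguish the two.
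\item[(G3)] The homology of $\C$ is free and lies in degrees $i(k-1)$ for $0\leq i\leq n-1$. The top group $H_d(\C)$ has as a basis the Browder brackets
\[
b_\tau=[\cdots[[x_1,x_{\tau(2)}],x_{\tau(3)}],\cdots,x_{\tau(n)}],
\]
where $\tau$ runs over the permutations of $\{2,\ldots,n\}$. The Hurewicz map of a $k$--fold loop space takes adjoints of Whitehead products to Browder brackets, up to sign \cite{Cohen}.
\end{itemize}

By (G3), the module $L=H_d(\C;\Zp)$ satisfies the hypothesis of Proposition~\ref{algebra}.

The target of $j_n$ is an $n$--homogeneous functor with coefficient spectrum $\C_+$. So $j_n$ factors through $P_nF$, and the composite
\[
D_nF(X)\lra P_nF(X)\lra\Omega^\infty\bigl(\C_+[X]\bigr)
\]
is induced by a map of $G$--spectra $\vartheta\colon\partial_nF\to\C_+$.

\begin{lem}\label{top}
The map $\vartheta$ induces an isomorphism on $H_d(-;\Zp)$.
\end{lem}

\begin{proof}
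Let $X$ be a wedge of $n$ spheres $S^a$ with $a\geq1$, and let $\iota_1,\ldots,\iota_n$ be the inclusions of the wedge summands of $\Sigma^kX$. The Whitehead product $[\cdots[\iota_1,\iota_{\tau(2)}],\cdots,\iota_{\tau(n)}]$ is adjoint to a class $w_\tau\in\pi_{na+d}F(X)$. This class dies when any one of the spheres is collapsed, so it comes from $\crn F(S^a,\ldots,S^a)$. By (G1), its image under $j_n$ lies in the image of
\[
\vartheta_*\colon\pi_{na+d}(\partial_nF\wedge S^{na})\lra\pi^s_{na+d}(\C_+\wedge S^{na}).
\]
By (G2) and (G3), the Hurewicz image of $(j_n)_*w_\tau$ is $\pm b_\tau$. Hence $\vartheta$ is surjective on $H_d$. Both groups are free of rank $(n-1)!$, so it is an isomorphism.
\end{proof}

Define finite free $G$--spectra
\[
Q=EG^{[n]}_+\wedge\partial_nF,\qquad W=\C_+\wedge M^{(n)},
\]
and let $\Theta$ be the composite
\[
\Theta\colon Q\lra\partial_nF\xrightarrow{\ \vartheta\ }\C_+\lra W,
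\]
in which the last map is induced by $S^0\to M$.

\begin{proposition}\label{order}
The image of $\Theta$ in $[Q,\HZ\wedge W]^G$ has order $p^{r+t}$.
\end{proposition}

\begin{proof}
Let $C=\HZ\wedge\C_+$, regarded as an object of $\mathcal{D}$. By Lemma~\ref{top}, $\HZ\wedge\partial_nF\cong\Sigma^dL$, and the cofibre $C'$ of $\vartheta\colon\Sigma^dL\to C$ has homology only in degrees at most $d-k+1$. After smashing with $\HZ$, the map $\partial_nF\to W$ becomes
\[
\Sigma^dL\xrightarrow{\ \eta\ }\Sigma^dL\otimes K\xrightarrow{\ \vartheta\otimes1\ }C\otimes K.
\]
Since $k=n+1$, the homology of $\Sigma^{-1}C'\otimes K$ lies in degrees below $d$. So $\Hom_{\mathcal{D}}(\Sigma^dL,\Sigma^{-1}C'\otimes K)=0$, and $\vartheta\otimes1$ is injective on $\Hom_{\mathcal{D}}(\Sigma^dL,-)$. By Proposition~\ref{algebra}, the displayed composite has order $p^{r+t}$.

Finally, the cofibre of $Q\to\partial_nF$ is $(d+n)$--connected, while $\HZ\wedge W$ has no homotopy above degree $d+n$. Therefore restriction from $[\partial_nF,\HZ\wedge W]^G$ to $[Q,\HZ\wedge W]^G$ is injective.
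\end{proof}

\subsubsection*{Hopf invariants of large order}

For a suspension $X=X'\wedge S^1$ write $X/q=X'\wedge P^2(q)$, and let $i\colon X\to X/q$ be the inclusion. Then $X/q$ is the cofibre of the degree $q$ map of $X$, and $\Sigma^\infty i$ is the smash product of $X$ with $S^0\to M$.

\begin{thm}\label{hopf}
There are a connected finite suspension $X_0$ and integers $e$ and $s_0\geq1$ with the following property. For every positive multiple $s$ of $s_0$ with $s\geq e$, there is a class $\beta_s\in\pi_{ns+e}F(\Sigma^sX_0)$ such that
\[
p^{r+t-1}(j_n)_*F(i)_*\beta_s\neq0.
\]
In particular $p^{r+t-1}$ does not annihilate the image of
\[
i_*\colon\pi_{ns+e+k}(\Sigma^{s+k}X_0)\lra\pi_{ns+e+k}(\Sigma^{s+k}X_0/q).
\]
\end{thm}

\begin{proof}
By Proposition~\ref{order}, Theorem~\ref{real} applies to $\theta=p^{r+t-1}\Theta$. It gives a finite spectrum $A$ and a degree $e$ such that $\theta_*$ is non-zero on $\pi_eQ[A]$. By Lemma~\ref{period} we may replace $A$ by a high suspension, changing $e$ accordingly. So we may assume that $A=\Sigma^\infty X_0$ with $X_0$ a connected finite suspension. Apply Lemma~\ref{period} again to obtain $s_0$.

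Let $s\geq e$ be a positive multiple of $s_0$, and put $X=\Sigma^sX_0$. There is a class in $\pi_{ns+e}Q[X]$ not killed by $\theta_*$. Let $x$ be its image in $\pi_{ns+e}(\partial_nF)[X]=\pi_{ns+e}D_nF(X)$. We have $W[X]=\C_+[X/q]$, and the last map in the definition of $\Theta$ induces $\C_+[i]$. Thus
\[
p^{r+t-1}\,\C_+[i]_*\,\vartheta_*x\neq0.
\]
The space $X$ is $s$--connected and $ns+e\leq(n+1)s$. By (G1), the image of $x$ in $\pi_{ns+e}P_nF(X)$ lifts to a class $\beta_s\in\pi_{ns+e}F(X)$. Since $j_n$ factors through $P_nF$, we have $(j_n)_*\beta_s=\vartheta_*x$. Naturality of $j_n$ gives
\[
(j_n)_*F(i)_*\beta_s=\C_+[i]_*\,\vartheta_*x,
\]
which proves the theorem.
\end{proof}

\section{Application: The optimal rate of exponent growth and the Barratt Conjecture}\label{sec4}

We keep the notation $q=p^r$, $n=p^t$ and $k=n+1$. Recall that for $q\neq2$ and $m\geq4$ the identity map of $P^m(q)$ has order $q$ \cite{Toda,Nbook}. Hence, for $q\neq2$, the identity map of $X/q$ is annihilated by $q$ whenever $X$ is a triple suspension.

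\begin{proof}[Proof of Theorem~\ref{main}]
Take $X_0$, $e$ and $s_0$ from Theorem~\ref{hopf}, and let $s$ be a large multiple of $s_0$. Put
\[
X=\Sigma^{s+k-1}X_0,\qquad Y=\Sigma X/q,\qquad c=s+k,\qquad N=ns+e+k-1.
\]
Let $f\colon X\to\Omega Y$ be adjoint to $i\colon\Sigma X\to Y$. Then $q[f]=0$, and $J(f)$ corresponds to $\Omega i$. The space $X$ is $(c-1)$--connected, and $N/c$ tends to $n$ as $s$ grows. So for large $s$ the space $X$ is an $\ell$--fold suspension and
\[
\ell<N<(n+\min\{\varepsilon,1\})c.
\]

Regard $\beta_s$ as an element of $\pi_{N+1}(\Sigma X)=\pi_N(J(X))$. The pair $(J(X),J_n(X))$ is $((n+1)c-1)$--connected, so $\beta_s$ comes from a class $\alpha\in\pi_N(J_n(X))$. By Theorem~\ref{hopf}, $p^{r+t-1}J(f)_*\alpha\neq0$. By Theorem~\ref{upper}, $p^{r+t}J(f)_*\alpha=0$. This proves (1).

The order of $f$ is exactly $p^r$. Indeed, suppose that $p^{r-1}[f]=0$. If $r=1$ then $J(f)$ is null homotopic, and if $r>1$ then Theorem~\ref{upper} gives $p^{r+t-1}J(f)_*\alpha=0$. Both contradict (1).

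For (2), let $p^t\leq n'<p^{t+1}$. By Theorem~\ref{upper}, $p^{r+t}$ annihilates $J(f)|_{J_{n'}(X)}$, and hence all its loopings. After at most $\ell$ loopings, the image of the induced map on homotopy groups still contains $J(f)_*\alpha$. So the order is exactly $p^{r+t}$.

For (3), let $q\neq2$. Replace $X$ by $X/q$, which is again a $(c-1)$--connected $\ell$--fold suspension when $s$ is large. Replace $f$ by the canonical inclusion $X/q\to\Omega\Sigma(X/q)=\Omega Y$, and $\alpha$ by $J_n(i)_*\alpha$. The new map $f$ is annihilated by $q$, since the identity of $Y$ is. The class $J(f)_*\alpha\in\pi_N(\Omega Y)$ is unchanged, and the arguments above apply as before.
\end{proof}

To see that the two conjectures fail, let $g\colon\Sigma X\to Y$ be adjoint to $f$. It is a map of order $p^r$ out of a double suspension, and the image of $g_*$ contains an element of order $p^{r+t}$. For $t\geq2$, neither this image nor $\Omega^2g$ is annihilated by $p^{r+1}$. If $p^r\neq2$, then $g$ can be taken to be an identity map.

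\begin{proof}[Proof of Theorem~\ref{noexp}]
Take $X_0$, $e$ and $s_0$ from Theorem~\ref{hopf}. Replacing $s_0$ by a multiple, assume that $s_0\geq\max\{e,4\}$. Put
\[
U=\Sigma^{s_0+k-1}X_0/q,\qquad P=P^{s_0+1}(q),\qquad Z=\Sigma(U\vee P).
\]
Then $Z$ is a finite double suspension. Its identity map has order $q$, since $q$ annihilates the identities of $U$ and $P$ and the latter has order $q$.

The space $U\wedge P$ is the cofibre of the degree $q$ map of $\Sigma^{s_0}U$, which is null homotopic. So $\Sigma^{s_0}U$ is a retract of $U\wedge P$, and by induction $\Sigma^{js_0}U$ is a retract of $U\wedge P^{(j)}$ for all $j\geq0$. The Hilton--Milnor decomposition \cite{Nbook}
\[
\Omega Z\simeq\Omega\Sigma P\times\Omega\Sigma\Bigl(\bigvee_{j\geq0}U\wedge P^{(j)}\Bigr)
\]
shows that $\pi_*(\Sigma^{js_0+1}U)$ is a direct summand of $\pi_*(Z)$ for every $j$.

Now $\Sigma^{js_0+1}U=\Sigma^{s+k}X_0/q$ with $s=(j+1)s_0$. Its homotopy groups are finite $p$--groups. By Theorem~\ref{hopf}, the one in degree $ns+e+k$ is not annihilated by $p^{r+t-1}$, so it contains an element of order $p^{r+t}$. These degrees are distinct for distinct $j$, which proves (1).

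For (2), let $X_t$ be the space given by Theorem~\ref{main}(3) for the parameter $t$, with $\ell=t+1$. Then $\Sigma X_t$ is $t$--connected, so $\bigvee_{t\geq1}\Sigma X_t$ is a double suspension of finite type. Its identity map has order $p^r$. It has each $\Sigma X_t$ as a retract, so its homotopy groups contain elements of order $p^{r+t}$ for every $t$.
\end{proof}

\begin{rem}
We recall the well-known reason why $p^r=2$ must be excluded from the statements about identity maps; compare \cite{Toda}. Suppose that $2$ annihilates the identity of a finite spectrum $T$, and let $M$ be the mod~$2$ Moore spectrum. Then $T\to T\wedge M$ has a retraction. In mod~$2$ cohomology this gives a map $x\mapsto x\otimes e_0+\phi(x)\otimes e_1$ which commutes with the Steenrod squares. By the Cartan formula,
\[
\phi\,Sq^j+Sq^j\phi=Sq^{j-1}\qquad\text{on }H^*(T;\Z/2).
\]
Since $Sq^j$ acts as zero for large $j$, descending induction shows that $Sq^0$ acts as zero. Thus $H^*(T;\Z/2)=0$. The integral homology of $T$ is annihilated by $2$, so it vanishes too, and $T$ is contractible.
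\end{rem}

\begin{rem}
Theorem~\ref{noexp} leaves open whether a single finite suspension of finite order can contain $p$--torsion of unbounded order in its homotopy groups. Moore's conjecture predicts that it cannot. If that prediction holds, then by Theorem~\ref{noexp} the exponent is not bounded by any function of the order of the identity map, and finiteness cannot be weakened to finite type.
\end{rem}

\end{document}
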